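\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A${}^\prime$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\cl{\textnormal{cl}}
\def\scl{\textnormal{scl}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\til{\widetilde}

\begin{document}

\title[The first accumulation point of scl]{The first accumulation point of stable commutator length in a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

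\begin{abstract}
Calegari and Fujiwara showed that the first accumulation point of stable commutator length in a non-elementary torsion-free hyperbolic group lies in $[1/12,1/2]$. We compute it for every non-elementary hyperbolic group $G$, with or without torsion. It equals $1/2-1/\nu(G)$, where, in the torsion-free case, $\nu(G)$ is the least $n$ for which two noncommuting elements satisfy a relation $ac^{k_1}\cdots ac^{k_n}=1$.

The values taken on torsion-free groups are exactly $1/6,1/4,3/10,1/3,\dots$ and $1/2$. So the optimal universal lower bound is $1/6$. For closed orientable hyperbolic $3$-manifolds it is $3/10$. We also give negative answers to the two questions that Calegari and Fujiwara asked about this invariant.
\end{abstract}

\maketitle

\section{Introduction}

The {\em commutator length} $\cl(g)$ of an element of a group $G$ counts the commutators needed to express $g$, and the {\em stable commutator length} is $\scl(g)=\liminf \cl(g^n)/n\in[0,\infty]$. Both depend only on the conjugacy class of $g$. The subject of this paper is the number
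$$\delta_\infty(G)=\sup\{s : \text{only finitely many conjugacy classes of $G$ have } \scl<s\},$$
that is, the first accumulation point of the values of $\scl$, counted with multiplicity.

The Accumulation Theorem of Calegari and Fujiwara \cite[Theorem B]{CF}, which extends a theorem of Calegari on closed hyperbolic manifolds \cite{Cal_length}, says that $1/12\le\delta_\infty(G)\le 1/2$ when $G$ is hyperbolic, non-elementary and torsion-free. In \cite[\S 6]{CF} they ask whether $1/12$ can be replaced by $1/4$. They also ask whether some universal bound survives in the presence of torsion, once elements with a power conjugate to its inverse are discarded. To our knowledge, their bounds have not been improved for general hyperbolic groups.

Much more is known for groups acting on trees. Duncan and Howie \cite{DH} proved the sharp gap $1/2$ in free groups. Sharp gaps were later found for well-aligned isometries of trees \cite{CFL} and for right-angled Artin groups \cite{Heuer}. Chen \cite{Chen} and Ivanov and Klyachko \cite{IK} obtained the bound $1/2-1/n$ for hyperbolic elements of free products with no torsion of order less than $n$. The work closest to ours is that of Chen and Heuer \cite{CH}. They call a subgroup $H\le G$ {\em $n$-relatively torsion-free} if there is no relation $ah_1\cdots ah_k=1$ with $a\notin H$, $h_i\in H$ and $1\le k<n$. They prove the bound $1/2-1/n$ for hyperbolic elements of a graph of groups whose edge groups have this property in the vertex groups.

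We show that the same condition, imposed on elementary subgroups, determines $\delta_\infty$ in every non-elementary hyperbolic group, although such a group need not split at all. A surface bounding a long geodesic is made of thin bands and of regions where bands meet. We assign angles to the ends of the bands, so that each region acquires an index. The angles are controlled only up to the additive errors of coarse geometry, but the index is an integer, and so the errors drop out of the final inequality. The count is a coarse relative of those in \cite{DH,Chen,CH}; see also \cite{Marchand}.

\subsection{Statement of results}

For an element $c$ of infinite order in a hyperbolic group $G$, let $E^+(c)$ be the subgroup of elements that commute with some nonzero power of $c$.

\begin{definition}\label{nu_def}
Let $\nu(G)\in\{2,3,\dots,\infty\}$ be the least $n\ge1$ for which there are $c$ of infinite order, $a\notin E^+(c)$ and $c_1,\dots,c_n\in E^+(c)$ with
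$$ac_1ac_2\cdots ac_n=1.$$
If there is no such relation, then $\nu(G)=\infty$.
\end{definition}

If $G$ is torsion-free, the groups $E^+(c)$ are the maximal cyclic subgroups. Then $\nu(G)$ is the least $n$ for which $ac^{k_1}\cdots ac^{k_n}=1$ for some integers $k_i$ and some noncommuting $a,c$.

In \S 2 we collect background and prove the upper bound for $\delta_\infty$. In \S 3 we cut surfaces into bands, and in \S 4 we prove the main theorem.

\begin{thmA}[Accumulation Formula]
Every non-elementary hyperbolic group $G$ satisfies
$$\delta_\infty(G)=\frac12-\frac1{\nu(G)}.$$
If $\nu(G)<\infty$, then only finitely many conjugacy classes have $\scl<\delta_\infty(G)$, and infinitely many have $\scl=\delta_\infty(G)$.
\end{thmA}

The lower bound comes from a uniform statement. Here $\tau$ is the stable translation length in the Cayley graph.

\begin{thmAA}[Long Element Theorem]
There is a function $T(\delta,|S|,n)$ with the following property. Let $G$ be $\delta$-hyperbolic with respect to a finite generating set $S$, and let $n$ be an integer with $3\le n\le\nu(G)$. Then every $g\in G$ with $\tau(g)\ge T(\delta,|S|,n)$ has $\scl(g)\ge 1/2-1/n$.
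\end{thmAA}

In \S 5 we find the optimal constants. The first of the next two theorems shows that $1/12$ can be replaced by $1/6$, but not by $1/4$.

\begin{thmB}[Realization Theorem]
The values of $\delta_\infty$ on non-elementary torsion-free hyperbolic groups are exactly the numbers $1/2-1/n$ with $n\in\{3,4,\dots,\infty\}$.
\end{thmB}

\begin{thmC}[$3$-Manifold Theorem]
If $M$ is a closed orientable hyperbolic $3$-manifold, then $\delta_\infty(\pi_1M)\ge 3/10$. Equality holds for the Weeks manifold.
\end{thmC}

One would like the finiteness statement in Theorem A to hold when $\nu(G)=\infty$ as well. In \S 6 we show that it does not.

\begin{thmD}[Approach from Below]
There is a torsion-free hyperbolic group with $\delta_\infty=1/2$ in which infinitely many conjugacy classes have $\scl<1/2$.
\end{thmD}

Following \cite{CF}, an element satisfies the {\em no mirror condition} if no nonzero power of it is conjugate to the inverse of that power. In \S 7 we answer the question about torsion. By Theorem A the universal bound $1/6$ persists in groups without $2$-torsion, but in general there is no bound.

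\begin{thmE}[Torsion Theorem]
For every $\epsilon>0$ there is a finitely generated virtually free group with infinitely many conjugacy classes that satisfy the no mirror condition and share one value of $\scl$, which lies in $(0,\epsilon)$.
\end{thmE}

\section{Background material}

\subsection{Hyperbolic groups}

In \S\S 2--4, $G$ is a hyperbolic group and $X$ is its Cayley graph for a finite generating set $S$. Triangles in $X$ are $\delta$-thin: points with the same image in the comparison tripod are at most $\delta$ apart. In these sections the constants implicit in $O(\cdot)$ depend only on $\delta$. We use the following standard facts; see \cite[III.H and III.$\Gamma$]{BH} for background.

\begin{enumerate}
\item[(H1)] A geodesic lies within $O(\log m)$ of any chain of $m\ge2$ geodesics with the same endpoints. Geodesic segments whose corresponding endpoints are $O(1)$ apart synchronously fellow travel at distance $O(1)$.
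\item[(H2)] If $M$ is large in terms of $\delta$, a bi-infinite $M$-local geodesic is a quasigeodesic, and lies within $O(1)$ of a geodesic line with the same ends.
\item[(H3)] If $h$ fixes both ends of a geodesic line $l:\R\to X$, there is a number $e(h)$ with $d(hl(s),l(s+e(h)))=O(1)$ for all $s$.
\item[(H4)] Only finitely many conjugacy classes have $\tau(g)=\lim d(1,g^j)/j$ below a given bound.
\end{enumerate}

An element $c$ of infinite order has two fixed points $c^\pm\in\partial X$. Their pointwise stabilizer is $E^+(c)$, and we write $E(c)$ for their setwise stabilizer. An element of $E(c)\setminus E^+(c)$ has finite even order and inverts a nonzero power of $c$. An element outside $E(c)$ carries $\{c^\pm\}$ to a disjoint pair. It follows that
\begin{equation}\label{growth}
\tau(c^jxc^{-j}y)\to\infty \quad\text{as } j\to\infty, \qquad\text{if } x,y\notin E(c).
\end{equation}
Indeed, the periodic path spelling this word consists of long quasigeodesic segments, with Gromov products at the breaks bounded independently of $j$.

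\subsection{Admissible surfaces}

Let $g$ have infinite order. An {\em admissible surface of degree $N>0$} for $g$ is a compact oriented surface $\Sigma$ mapping to a $K(G,1)$, whose boundary components cover a loop representing $g$ with positive degrees of sum $N$. By \cite[Propositions 2.10 and 2.13]{Cal_book},
\begin{equation}\label{scl_surface}
\scl(g)=\inf_\Sigma \frac{-\chi(\Sigma)}{2N},
\end{equation}
where $\Sigma$ ranges over connected admissible surfaces. No such surface is a disk. If one is an annulus, then a nonzero power of $g$ is conjugate to its inverse.

\subsection{The upper bound}

If a product of $n$ conjugates of $g$ is trivial, then a sphere with $n$ holes is admissible of degree $n$, so $\scl(g)\le 1/2-1/n$. This is \cite[Theorem 2.4]{IMT}. We produce such products by a commutator trick from the study of generalized torsion \cite{NR,Teragaito}.

\begin{prop}\label{upper}
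If $G$ is non-elementary, then infinitely many conjugacy classes have $\scl\le 1/2-1/\nu(G)$. Moreover, $\nu(G)=2$ if and only if some element of infinite order is conjugate to its inverse. In particular $\nu(G)\ge3$ if $G$ has no $2$-torsion.
\end{prop}

\begin{proof}
Suppose $aca^{-1}=c^{-1}$ with $c$ of infinite order. Then $a\notin E^+(c)$ and $a^2\in E^+(c)$, so $\nu(G)=2$. The powers of $c$ give infinitely many classes with $\scl=0$.

Now suppose there is no such pair, so that $E(c)=E^+(c)$ for all $c$. Choose $c$ of infinite order and $a\notin E(c)$, and put $g_j=c^jac^{-j}a^{-1}$. Then $\tau(g_j)\to\infty$ by \eqref{growth}. As $g_j$ bounds a one-holed torus, $\scl(g_j)\le1/2$. This settles the case $\nu(G)=\infty$.

If $\nu(G)=n<\infty$, take $a,c,c_i$ as in Definition~\ref{nu_def}. For infinitely many $j$, the element $c^j$ commutes with every $c_i$. Conjugating the relation by $c^j$ gives
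$$1=\prod_{i=1}^n g_jac_i=\prod_{i=1}^n w_ig_jw_i^{-1},\qquad w_i=ac_1\cdots ac_{i-1}.$$
Hence $\scl(g_j)\le1/2-1/n$. Also $n\neq2$, since $g_j$ is not conjugate to its inverse when $j$ is large.
\end{proof}

\section{Bands in admissible surfaces}

We show that an admissible surface consists of thin bands together with regions whose size is linear in their topological complexity. It matters that this holds for each region separately.

\subsection{Polygons}

The next lemma is an oriented version of a lemma of Ol'shanskii \cite{Ol_res}.

\begin{lemma}\label{polygon}
There is $C_0=C_0(\delta)$ with the following property. Let $L\ge1$, and let $\mathcal S$ be a set of sides of a geodesic $m$-gon in $X$, of total length greater than $C_0Lm$. Then the boundary circle of the polygon contains oriented segments $I,J$ of length $L$ with disjoint interiors, such that $I$ lies in a side from $\mathcal S$, $J$ lies in a side, and $d(I(s),J(L-s))\le C_0$ for $0\le s\le L$.
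\end{lemma}

\begin{proof}
Suppose $m>100$. Divide the boundary into three arcs, each of at most $m/3+1$ sides. Apply (H1) to the sides of the triangle spanned by the division points. Its center is $O(\log m)$ from some point of each arc. These three points cut the boundary into three gaps. Giving each side weight one, the heaviest gap has weight between $m/3$ and $2m/3+2$. Cut the polygon along a geodesic joining the ends of that gap. The cut has length $O(\log m)$. The two new polygons have $m_1,m_2\ge4$ sides, with $m_1+m_2\le m+4$ and $m_i\le 2m/3+5$. In terms of $\mu=m-4$, this gives $\mu_1+\mu_2\le\mu$ and $\mu_i\le\frac34\mu$.

Repeat until every piece has at most $100$ sides. Among the polygons met in the process with $(4/3)^j<\mu\le(4/3)^{j+1}$, none descends from another, so there are at most $(3/4)^jm$ of them. Since $\sum (j+1)(3/4)^j$ converges, the number of cuts and their total length are both $O(m)$.

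Triangulate each final piece by geodesic diagonals. In each triangle, match points with the same image in the comparison tripod. Following these matchings across the diagonals pairs off all but finitely many boundary points of the piece. The pairing consists of $O(1)$ orientation-reversing isometries between segments of different sides, and paired points are at most $100\delta$ apart.

Over all pieces we have $O(m)$ such isometries. The points of $\mathcal S$ that are paired with points of cuts have measure $O(m)$. So if $C_0$ is large, one of the isometries pairs a segment of length $L$ in a side from $\mathcal S$ with a segment of an original side.
\end{proof}

\subsection{Rungs and bands}

Fix $g$ of infinite order, and write $\tau=\tau(g)$. Let $l$ be a geodesic line from $g^-$ to $g^+$. The function $j\mapsto e(g^j)$ of (H3) is additive up to $O(1)$, so $e(g^j)=j\tau+O(1)$. Define $\gamma(s+j\tau)=g^jl(s)$ for $0\le s<\tau$ and $j\in\Z$. The map $\gamma$ need not be continuous, but
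$$\gamma(s+\tau)=g\gamma(s),\qquad d(\gamma(s),l(s))=O(1).$$

Let $\Sigma$ be a connected admissible surface of degree $N$ with $\chi(\Sigma)<0$. Give the loop representing $g$ length $\tau$, so that $\partial\Sigma$ has length $N\tau$. On lifting to the universal cover, each point of $\partial\til\Sigma$ acquires {\em coordinates} $(f,s)\in G\times\R$, well defined up to the equivalence generated by
$$(fg,s)\sim(f,s+\tau).$$
Along one boundary line we may take $f$ constant and $s$ an oriented arclength parameter. The group $\pi_1\Sigma$ acts on $f$ by left multiplication through its image in $G$. Thus $\Phi(f,s)=f\gamma(s)$ defines an equivariant map $\Phi:\partial\til\Sigma\to X$. The {\em span} of a path in $\Sigma$ is the distance between the $\Phi$-images of the endpoints of a lift, whenever these are defined.

\begin{definition}
Let $C=C(\delta)$ be the constant chosen in the next proof. A {\em rung} is an essential properly embedded arc in $\Sigma$ of span at most $C$. A {\em band} is a rectangle in $\Sigma$ whose two {\em ends} are rungs and whose two {\em sides} lie in $\partial\Sigma$. Its {\em length} is the sum of the lengths of its sides. A single rung counts as a band of length zero.
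\end{definition}

Cutting out finitely many disjoint bands leaves compact surfaces, which we call {\em regions}. The {\em free boundary} of a region $P$ is the part of $\partial P$ coming from $\partial\Sigma$. Write $|P|$ for its length, $k(P)$ for the number of band ends in $\partial P$, and
$$t(P)=k(P)-2\chi(P).$$
Then $k(P)\le t(P)+2$ and $\sum_P t(P)=-2\chi(\Sigma)$. Since rungs are essential and $\chi(\Sigma)<0$, we have $t(P)\ge0$, with equality only when $P$ is itself a band.

\begin{prop}\label{bands}
There is $K=K(\delta)$ such that $\Sigma$ contains a finite set of disjoint bands for which every region satisfies $t(P)\ge1$ and $|P|\le Kt(P)$.
\end{prop}

The device of cutting a surface along a shortest graph, used below, also comes from work of Ol'shanskii \cite{Ol_surf}.

\begin{proof}
Suppose we have a finite set of disjoint rungs, possibly empty, and a region $P$ with $t=t(P)\ge1$ and $|P|>Kt$. We claim that $P$ contains a further rung, disjoint from the others, whose endpoints are at distance at least $1$ in $\partial\Sigma$ from all previous endpoints.

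The claim suffices. Since $\partial\Sigma$ is compact, the process of adding such rungs stops. We then take as bands the maximal unions of consecutive regions with $t=0$, together with the remaining rungs.

To prove the claim, define a {\em cutting graph} to be a finite graph $\Theta\subset P$ with the following properties and extra data. It meets $\partial P$ only in vertices on the free boundary. It cuts the interior of $P$ into open disks. It comes with an equivariant extension of $\Phi$ to the lifts of its interior vertices. Its {\em cost} is the sum of the spans of its edges. Choose $\Theta$ with cost within $1$ of the infimum.

The cost does not increase if we delete an edge between distinct disks, prune an interior vertex of valence one, or suppress an interior vertex of valence two. So we may assume that there is a single disk, and that interior vertices have valence at least $3$. If there are $V$ interior vertices and $E$ edges, then $3V\le2E$ and $V-E+1=\chi(P)$. Hence $E\le3(1-\chi(P))=O(t)$.

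Cutting along $\Theta$ therefore gives a polygon $\Delta$ with $O(t)$ sides. Each side is an edge of $\Theta$, a rung, or a segment of free boundary. Lift $\Delta$ to $\til\Sigma$, apply $\Phi$ to its vertices, and join the images by geodesics. On a free side, $\Phi$ is within $O(1)$ of a unit speed geodesic. So we may identify that side linearly with the corresponding geodesic side, at the price of errors $O(1)$ in positions and lengths.

Apply Lemma~\ref{polygon} to the set of free sides. For any $L$, if $K$ is large enough, we obtain segments $I$ and $J$ with $I$ in the free boundary. Matched points of $I$ and $J$ have images $O(1)$ apart, with a bound independent of $L$. Let $C$ be this bound. Now fix $L$ large compared with $C$ and $\delta$, and then fix $K$. Since $L>C$, the segment $J$ does not lie in a rung.

Suppose $J$ lies in an edge of $\Theta$. Subdivide that edge at the ends of $J$, sending the new vertices to the corresponding points of the geodesic side. Since the matching reverses orientation, the ends of $I$ can be joined to the matching ends of $J$ by two arcs in $\Delta$ with disjoint interiors. Add these arcs to $\Theta$. They cut $\Delta$ into three disks. The middle disk is bounded by $I$, $J$ and the two arcs, so it abuts $J$ from one side only. Deleting $J$ merges it with a different disk. The result is a cutting graph whose cost has dropped by at least $L-2C>1$, a contradiction.

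So $J$ lies in the free boundary. Join the midpoints of $I$ and $J$ by an arc in $\Delta$. Its span is at most $C$. Its endpoints are at least $L/2-O(1)$ from each other in $\partial\Sigma$, and from all previous endpoints. If it were inessential, the endpoints of a lift would lie on one boundary line, and its span would be at least $L/2-O(1)>C$. So it is the required rung.
\end{proof}

We record the geometry of a band of length $\ell$ attached to a region $P$. Lift to $\til\Sigma$. Suppose the oriented boundary of $P$ arrives at the end of the band at the point $(f,y)$, crosses the rung, and leaves from $(f',x)$. The sides of the band then have parameters $[y,y+\ell']$ and $[x-\ell'',x]$, where $\ell'+\ell''=\ell$. Both ends are rungs, so $|\ell'-\ell''|=O(1)$. By (H1) there is $C_1=C_1(\delta)$ with
\begin{equation}\label{thin}
d\bigl(f\,l(y+s),\,f'l(x-s)\bigr)\le C_1\qquad\text{for } 0\le s\le\ell/2.
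\end{equation}
This holds for every choice of coordinates for the two points.

\section{The Accumulation Formula}

The invariant $\nu(G)$ enters through one lemma. It concerns elements that fold the negative half of a geodesic onto the positive half for a long time.

\begin{lemma}\label{fold}
For each $D$ there is $R(D)$, depending only on $D,\delta,|S|$, with the following property. Let $l$ be a geodesic line, $o\in\R$ and $k\ge1$. Suppose $h_1\cdots h_k=1$ and
$$d\bigl(h_i\,l(o-s),\,l(o+s)\bigr)\le D\qquad\text{for all $i$ and all } 0\le s\le R(D).$$
Then $k\ge\nu(G)$.
\end{lemma}

\begin{proof}
We may take $o=0$. Write $R=R(D)$, $a=h_1$ and $c_i=h_ia^{-1}$, so that $c_1a\cdots c_ka=1$. Each element of $Y=\{c_1,\dots,c_k\}$ moves each point of $l[0,R]$ by at most $2D$. Identify vertices of $X$ with elements of $G$. For each vertex $l(s)$ with $0\le s\le R$, the map $y\mapsto l(s)^{-1}y\,l(s)$ then embeds $Y$ in the ball of radius $2D$ in $G$.

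Fix an integer $M$ that is large compared with $D$ and $\delta$. To each such $s$ attach this embedding, together with the word read along $l[s,s+M]$. The number of possibilities is bounded in terms of $D,\delta,|S|$. So for large $R$ there are $s_1$ and $s_2\ge s_1+M$ with the same data. The element $c=l(s_2)l(s_1)^{-1}$ commutes with every $c_i$, and it carries $l[s_1,s_1+M]$ to $l[s_2,s_2+M]$. Hence $\bigcup_j c^jl[s_1,s_2]$ is an $M$-local geodesic. By (H2), $c$ has infinite order, and $l(s_1),l(s_2)$ are within $O(1)$ of a geodesic joining $c^-$ to $c^+$.

If $a\in E^+(c)$, then by (H3) the displacements of $a$ at these two points differ by $O(1)$. But $a^{-1}l(s)$ is within $D$ of $l(-s)$, so the displacement at $l(s)$ is within $D$ of $2s$. This gives $2M\le 2D+O(1)$, contrary to the choice of $M$. So $a\notin E^+(c)$, and $k\ge\nu(G)$.
\end{proof}

We may assume that $R(D)$ is nondecreasing in $D$.

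\begin{proof}[Proof of Theorem A${}^\prime$]
Let $\Sigma$ be a connected admissible surface of degree $N$ for $g$. Since $\nu(G)\ge3$, no element of infinite order is conjugate to its inverse, so $\chi(\Sigma)<0$. By \eqref{scl_surface}, we must show that
\begin{equation}\label{goal}
N\le-\frac n{n-2}\,\chi(\Sigma).
\end{equation}
Take bands as in Proposition~\ref{bands}, and put $U=2R(C_1)$.

\medskip
{\noindent\bf Step 1: angles.} We assign a real {\em angle} to each end of each band. In the notation of \eqref{thin}, the angle will be congruent to $y-x$ modulo $\tau$. The two angles $u,u^*$ of a band of length $\ell$ will satisfy
\begin{equation}\label{angles}
u+u^*+\ell=\tau,\qquad u,u^*\ge-U.
\end{equation}

At one end, choose $u\equiv y-x$ in $[-U,\tau-U)$, and put $u^*=\tau-\ell-u$. The boundary of the region at the other end arrives at $x-\ell''$ and leaves from $y+\ell'$, so $u^*$ is in the right congruence class.

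Suppose $u^*<-U$. Choose coordinates with $y-x=u-\tau$. Put $s_0=(\tau-u)/2$ and $o=y+s_0=x-s_0$. Then $s_0>U/2$ and $\ell/2-s_0=-u^*/2>U/2$. By \eqref{thin}, the element $h=f^{-1}f'$ satisfies
$$d\bigl(l(o+s),\,h\,l(o-s)\bigr)\le C_1\qquad\text{for } |s|\le R(C_1).$$
So Lemma~\ref{fold} applies to the relation $h\cdot h^{-1}=1$ and gives $\nu(G)\le2$. This contradiction proves \eqref{angles}.

\medskip
{\noindent\bf Step 2: the index.} This step applies to any subset of our bands. Define the {\em index} of a region $P$ by
$$i(P)=\frac1\tau\Bigl(|P|-\sum u\Bigr),$$
summing over the angles at the band ends in $\partial P$. As we go around $\partial P$, the coordinate $s\in\R/\tau\Z$ increases at unit speed along the free boundary, and changes by $-u$ across each rung. Therefore {\em $i(P)$ is an integer}.

The length $N\tau$ of $\partial\Sigma$ is the sum of the $|P|$ and of the lengths of the bands. If there are $B$ bands, \eqref{angles} gives $N=B+\sum_P i(P)$. Since $\chi(\Sigma)=\sum_P\chi(P)-B$, we obtain
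\begin{equation}\label{count}
N=-\chi(\Sigma)+\sum_P\bigl(\chi(P)+i(P)\bigr).
\end{equation}

Call a region {\em small} if it is a disk with $k(P)<n$.

\medskip
{\noindent\bf Claim.} {\em Let $P$ be small with $|P|\le D$. If every band adjacent to $P$ is longer than $2R(C_1+2D+2nU)$, then $i(P)\ne0$.}
\medskip

Suppose $i(P)=0$, and lift $P$ to $\til\Sigma$. Let its free sides, in cyclic order, have coordinates $(f_j,[x_j,y_j])$ for $1\le j\le k$. Let $u_j$ be the angle that follows side $j$. Choose the coordinates one after another so that $x_{j+1}=y_j-u_j$. After a full circuit we have $x_{k+1}=x_1+\tau\, i(P)=x_1$, and hence $f_{k+1}=f_1$. So the elements $h_j=f_j^{-1}f_{j+1}$ satisfy $h_1\cdots h_k=1$.

During the circuit the parameter increases by at most $D+nU$ in total, and it returns to its initial value $o=x_1$. So all $x_j$ and $y_j$ are within $D+nU$ of $o$. By \eqref{thin}, the $h_j$ satisfy the hypothesis of Lemma~\ref{fold} with the constant $C_1+2D+2nU$. Thus $k\ge\nu(G)\ge n$, a contradiction. This proves the Claim.

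\medskip
{\noindent\bf Step 3: absorbing short bands.} Define nondecreasing sequences by
$$D_3=K,\qquad R_k=2R(C_1+2D_k+2nU),\qquad D_{k+1}=2D_k+R_k.$$
As long as some small region $P$ is adjacent to a band of length at most $R_{k(P)}$, remove that band from the collection, so that it merges with the regions at its ends. The quantity $t$ is additive under such mergers. In particular every disk region still has $k(P)\ge3$.

Throughout this process, small regions satisfy $|P|\le D_{k(P)}$. This is true at the start, because $K(k-2)\le D_k$. A new small region with $k$ ends can only come from two distinct disks with $k_1+k_2-2=k$. Then $k_1,k_2<k$, so both disks were small, and the new region has $|P|\le2D_{k-1}+R_{k-1}=D_k$.

The same observation shows that every merger lowers the number of small regions. A final region $P$ contains at most $t(P)$ original regions, so it has absorbed at most $t(P)$ bands. Hence $|P|\le(K+R_n)t(P)$. Since $k(P)\le3t(P)$ and all angles are at least $-U$,
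\begin{equation}\label{index_bound}
i(P)\le \frac{K'}{\tau}\,t(P),\qquad\text{where } K'=K+R_n+3U.
\end{equation}
By the Claim, no final region is small with index zero.

\medskip
{\noindent\bf Step 4: conclusion.} Put $T=2(n-2)K'$, and suppose $\tau\ge T$. We check that every final region satisfies
$$\chi(P)+i(P)\le\frac{t(P)}{n-2}.$$
If $i(P)\ge1$, the left side is at most $2i(P)$, and \eqref{index_bound} applies. If $i(P)\le0$, the left side is nonpositive unless $P$ is a disk of index zero, in which case it equals $1$. Such a disk is not small, so $t(P)\ge n-2$.

Sum over $P$. As $\sum t(P)=-2\chi(\Sigma)$, equation \eqref{count} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem A]
For every integer $n$ with $2\le n\le\nu(G)$, only finitely many conjugacy classes have $\scl<1/2-1/n$. This is trivial for $n=2$, and follows from Theorem A${}^\prime$ and (H4) for $n\ge3$. Together with Proposition~\ref{upper}, this gives all the assertions.
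\end{proof}

\begin{remark}
We did not assume that $g$ is primitive. So if $\nu(G)\ge3$, we may apply Theorem A${}^\prime$ to a power of any $g$ of infinite order, and obtain $\scl(g)\ge 1/(6\lceil T/\tau(g)\rceil)$ with $T=T(\delta,|S|,3)$. As $\tau(g)$ is bounded below in terms of $\delta$ and $|S|$, this recovers the Gap Theorem \cite[Theorem A]{CF} for these groups.
\end{remark}

\section{Optimal constants}

\subsection{Free-by-cyclic groups}

Let $\phi$ be an automorphism of a free group $F$ of finite rank at least $2$. It is {\em fully irreducible} if no positive power preserves the conjugacy class of a proper nontrivial free factor. It is {\em atoroidal} if no positive power preserves a nontrivial conjugacy class. We use the following results.
\begin{enumerate}
\item If $\phi$ is fully irreducible but not atoroidal, it is induced by a homeomorphism of a compact surface with one boundary component \cite[Theorem 4.1]{BeH}.
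\item If $\phi$ is atoroidal, then $F\rtimes_\phi\Z$ is hyperbolic \cite{Brinkmann}.
\item Every nontrivial finitely generated subgroup $H\le F\rtimes_\phi\Z$ has a finite aspherical presentation complex, and $\chi(H)\le0$ (\cite{FH}; see \cite[\S 2]{Mutanguha}).
\item If $\phi$ is fully irreducible and atoroidal, then every finitely generated noncyclic subgroup of $F\rtimes_\phi\Z$ with $\chi=0$ has finite index \cite[Theorem 4.3]{Mutanguha}.
\end{enumerate}

\begin{proof}[Proof of Theorem B]
Theorem A and Proposition~\ref{upper} show that no other values occur. Nonabelian free groups have $\nu=\infty$. Given an integer $n\ge3$, let $F$ be free on $x,y,z$, and define
$$\phi(x)=y,\qquad\phi(y)=z,\qquad\phi(z)=(xy^{n-2})^{-1}.$$
Let $G_n=F\rtimes_\phi\langle t\rangle$, where $twt^{-1}=\phi(w)$. This group is torsion-free. We show that it is hyperbolic and that $\nu(G_n)=n$.

On $H_1(F;\Q)$, the map $\phi$ has characteristic polynomial $Q(\lambda)=\lambda^3+(n-2)\lambda+1$. This is irreducible, because $Q(\pm1)\ne0$. A root $\alpha$ is a unit of degree $3$, so it is not a root of unity. No power $\alpha^j$ with $j\ne0$ is rational, since the only rational units are $\pm1$. So each such power has degree $3$, and $\phi^j$ preserves no proper nonzero subspace of $H_1(F;\Q)$. In particular $\phi$ is fully irreducible.

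A surface with one boundary component and fundamental group $F$ is nonorientable, and its boundary spans a line in $H_1(F;\Q)$. So $\phi$ is atoroidal by (1), and $G_n$ is hyperbolic by (2). The relation
$$x\cdot tx^{n-2}t^{-1}\cdot t^3xt^{-3}=1$$
shows that $\nu(G_n)\le n$.

Conversely, suppose $ac^{k_1}\cdots ac^{k_m}=1$ with $a,c$ noncommuting, and let $H=\langle a,c\rangle$. The relation gives $b_1(H)\le1$, so $\chi(H)=1-b_1+b_2\ge0$. By (3) and (4), $H$ has finite index.

Let $G_n$ act on $\C$, with $x,y,z$ translating by $1,\alpha,\alpha^2$ and $t$ multiplying by $\alpha$. The image of $H$ is nonabelian, because $H$ contains nonzero powers of $x$ and $t$. Let $a$ and $c$ have linear parts $\alpha^p$ and $\alpha^q$. Then $mp+q\sum k_i=0$. If $q=0$, both would be translations, so $q\neq0$. Move the origin to the fixed point of $c$. Then $c(w)=\alpha^qw$ and $a(w)=\alpha^pw+\beta$ with $\beta\ne0$.

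The translation part of the relation now reads $\beta(\alpha^{e_1}+\dots+\alpha^{e_m})=0$ for some integers $e_i$. So $Q(\lambda)$ divides $\sum\lambda^{e_i}$ in $\Z[\lambda^{\pm1}]$. Setting $\lambda=1$ shows that $n$ divides $m$.
\end{proof}

\subsection{Hyperbolic $3$-manifolds}

\begin{proof}[Proof of Theorem C]
Let $G=\pi_1M\subset\textnormal{PSL}(2,\C)$. We know that $\nu(G)\ge3$, and must exclude the values $3$ and $4$. Take a relation as in Definition~\ref{nu_def}. After conjugating and lifting to $\textnormal{SL}(2,\C)$,
$$c_i=\begin{pmatrix}\lambda_i&0\\0&\lambda_i^{-1}\end{pmatrix},\qquad a=\begin{pmatrix}p&q\\r&s\end{pmatrix}.$$
Here $qr\neq0$, since $a$ fixes neither fixed point of $c$. The off-diagonal entries of $ac_ia$ are $qT_i$ and $rT_i$, where $T_i$ is the trace of $ac_i$. As $G$ is torsion-free, $T_i\notin\{0,\pm1\}$.

If $n=3$, then $ac_1a=\pm c_3^{-1}a^{-1}c_2^{-1}$. Comparing the products of the off-diagonal entries gives $T_1^2=1$, a contradiction.

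If $n=4$, then $ac_1a=\pm c_4^{-1}(ac_3a)^{-1}c_2^{-1}$. Comparing the ratios of the off-diagonal entries gives $\lambda_2^2=\lambda_4^2$, so $c_2=c_4$ in $G$. By symmetry $c_1=c_3$. Then $(ac_1ac_2)^2=1$, so $ac_1ac_2=1$, contradicting $\nu(G)\ge3$. Hence $\nu(G)\ge5$ and $\delta_\infty(G)\ge3/10$.

The group of the Weeks manifold has generators $a,b$ satisfying
$$abab^{-1}a^{-1}b^{-1}aba^3=1;$$
see \cite[\S 2]{Teragaito}, with filling slope $5/1$. In terms of the generators $a$ and $c=ab$, this reads $cac^{-2}aca^3=1$. So $\nu\le5$ for this group.
\end{proof}

\begin{question}
Which values of $\nu$ occur for closed orientable hyperbolic $3$-manifolds?
\end{question}

\section{Approaching $1/2$ from below}

Let $F$ be free on $a,b$. We need to control the two-generator subgroups of a quotient of $F$, and use a theorem of Kapovich and Schupp, based on the method of Arzhantseva and Ol'shanskii. A {\em folded graph} is a finite connected graph immersed in the rose with petals $a,b$. Call a reduced word $w$ {\em readable} if it labels a path in a folded graph, other than the rose, of rank at most $2$ and with at most $|w|/8$ edges.

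\begin{theorem}[{\cite[Theorem 5.2]{KS}, with $m=L=2$ and $\mu=1/8$}]\label{KS_thm}
Let $G=\langle a,b\mid r_1,r_2\rangle$ satisfy $C'(1/300)$. Suppose that neither $r_i$ is a proper power, and that no cyclic subword of $r_i$ of length at least $|r_i|/2$ is readable. Then $G$ is torsion-free, one-ended and hyperbolic, and every pair generating a non-free subgroup of $G$ is Nielsen equivalent to $(a,b)$.
\end{theorem}

Put $z=ba^{-1}b^{-1}a$, and let $\iota$ be the automorphism of $F$ that inverts $a$ and $b$. For a large integer $n$, list the positive words of length $n$ in $a,b$ as $u_1,\dots,u_{2^n}$. Define
$$r=u_1z^2u_2z^2\cdots u_{2^n}z^2,\qquad G=\langle a,b\mid r,\ \iota(r)\rangle.$$

\begin{lemma}
For large $n$, this presentation satisfies the hypotheses of Theorem~\ref{KS_thm}.
\end{lemma}

\begin{proof}
The word $r$ is cyclically reduced, of length $(n+8)2^n$. Its maximal positive cyclic subwords are copies of $ab$ and the {\em blocks} $au_ib$, and they are separated by copies of $a^{-1}b^{-1}$. Each word $b^{-1}(au_ib)a^{-1}$ occurs exactly once among the cyclic words $r^{\pm1},\iota(r)^{\pm1}$. So the relators are not proper powers, and pieces have length $O(n)$.

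For readability it suffices by symmetry to consider $r$. Suppose that a cyclic subword $w$ with $|w|\ge|r|/2$ is readable in $\Gamma$. We may assume that the path covers $\Gamma$. Then $\Gamma$ has at most two vertices of valence one, and hence at most four {\em branch vertices}, of valence at least three.

We claim that from every vertex, some positive word of length $6$ cannot be read. Suppose that all of them can be read from $v$. Let $V_j$ be the set of vertices reached from $v$ by positive words of length between $1$ and $j$. Every vertex of $V_5$ is a branch vertex, so $V_j=V_{j+1}$ for some $j\le4$. The letters $a$ and $b$ then act on $V_j$ by injections, hence by permutations. So $\Gamma$ is a finite cover of the rose. Having rank at most $2$, it is the rose, which is excluded.

Thus $O(\rho^s)$ positive words of length $s$ can be read starting at a given vertex, where $\rho=63^{1/6}<2$. By symmetry the same holds for words ending at a given vertex. So only $O(n\rho^n)$ blocks are read along paths that meet a branch vertex.

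The word $w$ contains at least $2^{n-1}-2$ blocks together with their two neighboring letters. If the path of such a block meets no branch vertex, it is a maximal positively directed path. Distinct paths of this kind share no edges, so there are at most $|r|/(8(n+2))\le2^{n-2}$ of them. Therefore $2^{n-1}-2\le2^{n-2}+O(n\rho^n)$, which fails for large $n$.
\end{proof}

\begin{lemma}\label{nu_infinite}
For large $n$ we have $\nu(G)=\infty$.
\end{lemma}

\begin{proof}
Otherwise some noncommuting pair satisfies a relation as in Definition~\ref{nu_def}, and so generates a non-free subgroup. By Theorem~\ref{KS_thm} the pair is the image of a basis $(A,B)$ of $F$. So some word $W=AB^{k_1}\cdots AB^{k_m}$ is trivial in $G$. Write $W$ as a cyclically reduced word in $a,b$. By Greendlinger's Lemma \cite[V.4]{LS}, it contains more than half of a cyclic conjugate of a relator or its inverse. Since $\iota(z)$ is a cyclic permutation of $z$, it contains eight consecutive letters of a power of $z$.

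Identify $F$ with the fundamental group of a cusped hyperbolic torus. Each basis of $F$ is dual, up to conjugacy, to an invariant tessellation of the upper half-plane by ideal quadrilaterals. The edges crossed by the axis of an element spell its cyclically reduced word in that basis, periodically. The element $W$ has an axis, since it is nonzero in $H_1(F)$.

By the first paragraph, this axis crosses eight consecutive edges with a common ideal vertex in the tessellation for $(a,b)$. Put that vertex at $\infty$, with stabilizer generated by $w\mapsto w+1$. Each tessellation has four vertical edges per period. So the endpoints of the axis are more than $1$ apart, and the axis crosses four consecutive vertical edges of the tessellation for $(A,B)$. These spell a commutator. Hence $A^{-1}$ occurs in the word $W$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem D]
By Lemma~\ref{nu_infinite} and Theorem A, $\delta_\infty(G)=1/2$. For $j\ge1$ put
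$$v=ba^{-j},\qquad g_j=v^2a^{-1}v^{-2}a.$$
Then $(a,v)$ is a basis of $F$, and $z=va^{-1}v^{-1}a$. With $w=a^{-1}v^2$, define an automorphism $\theta$ of $F$ by $\theta(a)=wa^{-1}w^{-1}$ and $\theta(v)=wv^{-1}w^{-1}$. Direct multiplication gives
\begin{equation}\label{identity}
h\,\theta(h)=g_j\qquad\text{for each } h\in\{a,\ va,\ z\}.
\end{equation}
The map $\theta$ acts on $H_1(F)$ by $-1$. By Nielsen's isomorphism $\textnormal{Out}(F)\cong\textnormal{GL}(2,\Z)$, it differs from $\iota$ by an inner automorphism. So $\theta(r)$ is trivial in $G$.

Since $b=(va)a^{j-1}$, we can write $r=h_1\cdots h_k$ with every $h_i\in\{a,va,z\}$. In a $K(G,1)$, take two $k$-gons with boundary labels $h_1\cdots h_k$ and $\theta(h_1)\cdots\theta(h_k)$. For each $i$, \eqref{identity} provides a triangle with sides $h_i$, $\theta(h_i)$ and $g_j$. Glue it to the $i$-th side of each $k$-gon. The result is an admissible surface of degree $k$ for $g_j$. It retracts to a graph with two vertices and $k$ edges, so
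$$\scl(g_j)\le\frac{k-2}{2k}<\frac12.$$

Finally, $g_j$ is conjugate to $a^j(b^{-1}ab)a^{-j}(ba^{-1}b^{-1})$. As $G$ is non-elementary, $b\notin E(a)$, and so neither $b^{-1}ab$ nor $ba^{-1}b^{-1}$ lies in $E(a)$. By \eqref{growth}, the $g_j$ represent infinitely many conjugacy classes.
\end{proof}

\section{Groups with $2$-torsion}

When $\nu(G)=2$, the equality $\delta_\infty(G)=0$ is due to elements that are conjugate to their inverses. Removing them does not restore a universal bound.

\begin{proof}[Proof of Theorem E]
Fix $m>1/(4\epsilon)$. For a finite interval $I\subset\Z$, let $V_I$ be the direct sum of groups $\langle e_i\rangle\cong\Z/3$ over $i\in I$. Let $s$ and $t$ be involutions acting by $se_is=e_{-i}$ and $te_it=e_{1-i}$. Put
$$C=V_{[1-m,m]},\qquad A=V_{[-m,m]}\rtimes\langle s\rangle,\qquad B=C\rtimes\langle t\rangle,\qquad\Lambda=A*_CB.$$
The element $\sigma=ts$ conjugates $e_i$ to $e_{i+1}$ for $-m\le i<m$. Let $g=e_0\sigma$. Then $g^m=e_0\cdots e_{m-1}\sigma^m$, and
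$$g^m\cdot sg^ms=(e_0\cdots e_{m-1})(e_m\cdots e_1)$$
has finite order. So every homogeneous quasimorphism $\varphi$ satisfies $2m|\varphi(g)|\le D(\varphi)$, where $D$ is the defect. The abelianization of $\Lambda$ is finite, so Bavard's formula $\scl(g)=\sup_\varphi|\varphi(g)|/2D(\varphi)$ \cite{Bavard} applies. It gives $\scl_\Lambda(g)\le1/(4m)<\epsilon$.

For $n\ge1$, reducing indices modulo $n$ maps $\Lambda$ to the wreath product of $\Z/3$ with the symmetric group of $\Z/n$. The image of $g^n$ is $\prod_{i\in\Z/n}e_i$. This is central of order $3$, so it is not conjugate to its inverse. Thus $g$ satisfies the no mirror condition, and $\scl_\Lambda(g)>0$ by \cite[Theorem A]{CF}.

Let $G=\Lambda*_C(C\times\langle u\rangle)$, with $u$ of infinite order. This is the fundamental group of a finite graph of finite groups, so it is virtually free. For $j\geq 1$, define $\psi_j:\Lambda\to G$ to be the inclusion on $A$ and conjugation by $u^j$ on $B$. Each $\psi_j$ is a section of the retraction $G\to\Lambda$ that kills $u$. Since homomorphisms do not increase $\scl$, we get $\scl_G(\psi_j(g))=\scl_\Lambda(g)$. The retraction also shows that $\psi_j(g)$ satisfies the no mirror condition.

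Killing all the $e_i$ maps $G$ onto $\langle s\rangle*\langle t\rangle*\langle u\rangle$, and sends $\psi_j(g)$ to $u^jtu^{-j}s$. These elements are pairwise nonconjugate.
\end{proof}

\end{document}
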